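\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{cor}{Corollary}
\newtheorem{question}{Question}
\renewcommand{\theenumi}{\roman{enumi}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\bd}{\partial}
\newcommand{\OB}{\mathrm{OB}}
\newcommand{\ot}{\mathrm{ot}}
\newcommand{\dist}{\mathrm{dist}}

\title[Vanishing Hofer distance in tight contact manifolds]{Legendrians with Vanishing Hofer Distance in Tight Contact Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
In every odd dimension at least seven, we construct a tight contact manifold in which the Shelukhin-Chekanov-Hofer pseudo-metric vanishes on one Legendrian isotopy class and is non-degenerate on another. The examples come from a closed weakly fillable contact five-manifold whose symplectization contains closed exact Lagrangians. This answers a question of Cant and of Dimitroglou Rizell. We also determine which orientable three-manifolds occur as such Lagrangians.
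\end{abstract}
\maketitle

\section{Introduction}

Let $(Y,\alpha)$ be a contact manifold and let $i_t:\Lambda\to Y$, $t\in[0,1]$, be an isotopy of closed Legendrians, with contact Hamiltonian $h_t=\alpha(\bd_t i_t)$. Its \emph{length} and its \emph{oscillation energy} are
\[
\int_0^1\max|h_t|\,\d t\qquad\text{and}\qquad\int_0^1(\max h_t-\min h_t)\,\d t .
\]
The isotopy \emph{disjoins} $\Lambda$ if no Reeb chord connects its two ends. Minimizing length defines the \emph{Shelukhin-Chekanov-Hofer pseudo-metric} $\dist_\alpha$ on a Legendrian isotopy class. Rosen and Zhang \cite{RZ} proved that for connected $\Lambda$ it is either non-degenerate or identically zero, and conjectured that the first case always holds. For closed $Y$ this is a theorem of Dimitroglou Rizell and Sullivan \cite{DRS}; see \cite{Ush,Hed} for earlier cases.

Cant \cite{Can} and Nakamura \cite{Nak} disproved the conjecture for open manifolds, using an argument of Sikorav. Write $SY=Y\times(0,\infty)$ for the symplectization, with Liouville form $\lambda=r\alpha$. We will use the following case of \cite[Theorem 2 and its corollary]{Can}.

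\begin{quote}
$(\ast)$ \emph{Let $L\subset SY$ be a closed connected exact Lagrangian. Its Legendrian lift to $(\R\times SY,\d z+\lambda)$ can be disjoined by strict contact isotopies of arbitrarily small oscillation energy, and the pseudo-metric vanishes on its isotopy class.}
\end{quote}
(Cant uses $\d z-\lambda$. Reversing $z$ and the sign of the form changes neither measurement.) Such Lagrangians exist when $Y$ is overtwisted \cite{Mur13,DR23}. Recently del Pino and Nakamura \cite{dPN} showed that every connected open contact manifold which is overtwisted at infinity has a contact form whose pseudo-metric vanishes on all isotopy classes. They also showed that all classes are degenerate in the contactizations built from closed overtwisted $Y$.

\subsection{Degeneracy without overtwisted disks}

To our knowledge, all earlier degenerate examples are derived from overtwisted disks, and none is known to be tight. Our first result covers the same dimensions as Cant's theorem.

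\begin{theorem}\label{thm:main}
For every $n\ge3$ there is a connected tight contact manifold $(Q^{2n+1},A)$ with the following properties.
\begin{enumerate}
\item It contains a Legendrian $\Lambda\cong S^2\times T^{n-2}$ which can be disjoined by strict contact isotopies of arbitrarily small oscillation energy, and $\dist_A$ vanishes identically on the isotopy class of $\Lambda$.
\item For every contact form on $Q$, the pseudo-metric is non-degenerate on the isotopy class of the standard Legendrian unknot.
\item Every compact subset of $Q$ has a neighborhood which embeds into a closed weakly fillable contact manifold of the same dimension.
\end{enumerate}
\end{theorem}

Thus tightness does not rescue the Rosen-Zhang conjecture. Moreover, both sides of their dichotomy can occur for a single contact form on a connected manifold.

\subsection{Exact Lagrangians in tight symplectizations}

Cant \cite[Question 2]{Can} and Dimitroglou Rizell \cite[Question 1.3]{DR23} asked whether the symplectization of a tight contact manifold can contain a closed exact Lagrangian. We show that it can.

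Following \cite{MNW}, a compact symplectic manifold $(W,\omega)$ with oriented boundary $Y^{2m+1}$ is a \emph{weak filling} if $\alpha\wedge(\omega+t\,\d\alpha)^m>0$ on $Y$ for all $t\ge0$. A filling is semipositive whenever $\dim W\le6$ or $c_1(W)$ vanishes on spheres. A closed contact manifold with a semipositive weak filling is tight. Indeed, an overtwisted manifold contains a plastikstufe inside a ball \cite{BEM}, and this obstructs such fillings \cite{Nie,MNW}.

Let $\tau$ be the right-handed Dehn twist of $T^*S^2$, and let $\OB(\psi)$ be the contact open book with page $T^*S^2$ and monodromy $\psi$.

\begin{theorem}\label{thm:lag}
The closed contact five-manifold $Z=\OB(\tau^{-2})$ is weakly fillable, and hence tight. For every closed connected orientable three-manifold $N$, the symplectization $SZ$ contains an exact Lagrangian diffeomorphic to $(S^2\times S^1)\#N$.

For every $m\ge2$ there is a closed, tight, weakly fillable contact manifold $Y_m^{2m+1}$ whose symplectization contains an exact Lagrangian $S^2\times T^{m-1}$.
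\end{theorem}

The filling comes from Seidel's observation that $\tau^2$ becomes Hamiltonian once the zero section is given non-zero area \cite{Sei}. Murphy and Siegel \cite{MuS} used this phenomenon to build subflexible manifolds, and open books with left-handed twists were studied in \cite{CDK}. As in \cite{Mur13}, the Lagrangian is obtained by filling a loose Legendrian and capping it with the $h$-principle of \cite{EM}. The main new step is to find such a filling without an overtwisted disk. We take a filling in a Weinstein cobordism from $Z$ to an overtwisted sphere, and arrange that it meets the cocore only once. Deleting that point leaves a Lagrangian in $SZ$.

As a by-product, Legendrian surgery does not preserve tightness in dimension five, in contrast with dimension three \cite{Wan}: one surgery turns $Z$ into $\OB(\tau^{-1})$, which is overtwisted \cite{CMP}.

\subsection{Sharpness}

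The two-sphere in Theorem \ref{thm:lag} is necessary.

\begin{theorem}\label{thm:obs}
Let $(W,\omega)$ be a semipositive weak filling of a closed contact manifold $Y$, and let $L\subset SY$ be a closed connected exact Lagrangian. Then $[\omega|_Y]$ is non-zero on the image of $\pi_2(L)\to H_2(Y;\R)$.
\end{theorem}

\begin{cor}
Closed exact Lagrangians occur in symplectizations of closed weakly fillable contact manifolds of dimension $2m+1\ge3$ if and only if $m\ge2$. For $m=2$, a closed connected orientable three-manifold occurs if and only if it has an $S^2\times S^1$ summand.
\end{cor}

\begin{proof}
Existence is Theorem \ref{thm:lag}. For $m\le 2$, Theorem \ref{thm:obs} shows that $\pi_2(L)\to H_2(L;\R)$ is non-zero. If $m=1$ this forces $L=S^2$. But a Lagrangian two-sphere has non-zero self-intersection, whereas the Liouville flow displaces $L$. If $m=2$ and $L$ is orientable with no $S^2\times S^1$ summand, then $\pi_2(L)$ is generated over $\pi_1(L)$ by separating spheres, which are null-homologous.
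\end{proof}

Weak fillability cannot be upgraded to strong fillability in Theorem \ref{thm:lag}, since such a symplectization embeds into no tame symplectic manifold \cite{Che,Can}. We do not settle the following cases.

\begin{question}
Can $\dist_\alpha$ be degenerate in a tight contact manifold of dimension three or five? Can the symplectization of a tight, but not weakly fillable, three-manifold contain a closed exact Lagrangian?
\end{question}

\section{Proofs of Theorems}

Theorem \ref{thm:lag} occupies \S\ref{sec:weak}--\S\ref{sec:higher}. Theorems \ref{thm:obs} and \ref{thm:main} are proved in \S\ref{sec:obs} and \S\ref{sec:main}.

Let $P=T^*S^2$, for the unit round sphere, with Liouville form $\lambda_P=-p\,\d q$. Let $g_u$ be the unit-speed geodesic flow on $\{p\ne0\}$. Put $\delta=1/100$, and fix a non-increasing function $f$ with $f=\pi$ near $0$ and $f=0$ on $[\delta,\infty)$. Then $\varphi=g_{-f(|p|)}$ extends smoothly over the zero section, and it is one of $\tau^{\pm1}$. On $\C$ we write $w=|w|e^{2\pi i\theta}$ and $\lambda_\C=\pi|w|^2\d\theta$. Reeb flows are denoted by $\rho_t$.

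\subsection{The weak filling}\label{sec:weak}

\begin{prop}\label{prop:weak}
The manifold $Z$ has a weak filling $W$ with $c_1(W)=0$.
\end{prop}

\begin{proof}
The pull-back of the area form of $S^2$ is exact on $\{p\ne0\}\simeq\R P^3$. So there is a closed two-form $\sigma_P$ which equals this pull-back on $\{|p|\le2\}$ and vanishes on $\{|p|\ge3\}$. For small $s\ge0$, the form $\omega_s=\d\lambda_P+s\sigma_P$ is symplectic.

We recall Seidel's deformation \cite{Sei}. On $\{|p|\le2\}$ the rotation action of $SO(3)$ has $\omega_s$-moment map $\mu_s=\pm q\times p\pm sq$, so $|\mu_s|^2=|p|^2+s^2$. Let $H_s=k(|\mu_s|)$, where $k'=\pm2f$ and $k=0$ on $[\delta,\infty)$. For $s>0$ this function is smooth and compactly supported. Its time-one map $\psi_s$ rotates a point $x$ about the axis $\mu_s(x)$ by the angle $\pm2f(|\mu_s(x)|)$. This is the identity wherever $\mu_s$ is small. Hence $\psi_s$ extends smoothly to $s=0$, and $\psi_0=\varphi^{\pm2}$. Choose the sign of $k$ so that $\psi_0=\tau^{-2}$.

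The mapping tori of $\psi_s$ on $\{|p|\le4\}$ form a smooth family. Identify them all with the mapping torus $E$ of $\psi_0$, smoothly in $s$, preserving the projection $\theta$ to $\R/\Z$, and by the identity on $\{|p|\ge2\}$. Then $\omega_s$ induces a smooth family of closed two-forms $\Omega_s$ on $E$. Since $\psi_0^*\lambda_P-\lambda_P$ has a compactly supported primitive, $\Omega_0=\d\eta$ for a form $\eta$ equal to $\lambda_P$ on $\{|p|\ge2\}$. First fix $s>0$ so small that
\[
\d\theta\wedge(c\,\Omega_0+(1-c)\Omega_s)^2>0\quad\text{for all }c\in[0,1].
\]
Then fix $M>\max|H_s|$ so large that
\begin{equation}\label{eq:dom}
(\eta+M\d\theta)\wedge(c\,\Omega_0+(1-c)\Omega_s)^2>0\quad\text{for all }c\in[0,1].
\end{equation}

Let $\chi$ be non-increasing and equal to $1$ on $[0,4]$, with a transverse zero at $5$. Define
\[
W=\{(x,w)\in P\times\C:\ \pi|w|^2\le M\chi(|p|)+H_s(x)\},\qquad\omega=\omega_s+\d\lambda_\C .
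\]
Over $\{|p|\le4\}$, the restriction of $\omega$ to $\bd W$ is $\omega_s+\d H_s\wedge\d\theta$. Its characteristics follow the Hamiltonian flow of $H_s$, so this part of $\bd W$ is identified with $(E,\Omega_s)$. Over $\{|p|\ge3\}$, the Liouville field of $\lambda_P+\lambda_\C$ points out of $W$, because $\pi|w|^2-M|p|\chi'(|p|)>0$ along $\bd W$.

The forms $\eta+M\d\theta$ and $\lambda_P+\lambda_\C$ agree on the overlap. Together they give the usual contact form $\alpha$ on $\OB(\psi_0)$. The weak filling inequality holds on $E$ by \eqref{eq:dom}, and on the rest of $\bd W$ because there $\omega=\d\alpha$. Finally $c_1(W)=0$, since $\omega$ is a deformation of the standard form on $T^*S^2\times\C$.
\end{proof}

\subsection{An isotopy with one crossing}\label{sec:iso}

Set $a(v)=\int_v^\infty sf'(s)\,\d s$, so that $-1/30<a\le0$. The map
\[
\tilde\varphi(x,\theta)=(\varphi(x),\theta+1+a(|p|))
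\]
of $P\times\R=J^1S^2$ preserves $\d\theta-p\,\d q$. Over $\{|p|>\delta\}$ its quotient is $\{|p|>\delta\}\times\R/\Z$. Let $B=\{|p|=1\}$, and glue in $B\times\{\pi|w|^2<1/\delta\}$, with the form $\lambda_P|_B+\lambda_\C$, by setting $\pi|w|^2=1/|p|$. The result $Y_\ot$ is the open book with monodromy $\varphi^{-1}$.

Let $\Gamma^*\subset Y_\ot$ be the image of the zero section at $\theta=1$. The slab $P\times(1/8,7/8)$ embeds into $Y_\ot\setminus\Gamma^*$.

The next proposition refines the proof in \cite{CMP} that the unknot is loose in a negative stabilization. We need the exact number of crossings, so we give a direct construction.

\begin{prop}\label{prop:iso}
There is a Legendrian isotopy $i_t:S^2\to Y_\ot$ such that:
\begin{enumerate}
\item it starts at a standard unknot in a Darboux ball disjoint from $\Gamma^*$;
\item it ends at a sphere $K$ which is loose in $Y_\ot\setminus\Gamma^*$;
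\item the map $(x,t)\mapsto i_t(x)$ meets $\Gamma^*$ exactly once, and transversally.
\end{enumerate}
\end{prop}

The unknot is not loose in $\OB(\tau)=S^5_{\mathrm{std}}$. So the proposition also fixes the sign of the twist: $Y_\ot=\OB(\tau^{-1})$.

\subsubsection{Legendrian spheres from plane curves}

Let $q_0$ be the north pole. For $u\in\R/2\pi\Z$ and $v>0$, consider the circles
\[
C(u,v)=g_u\{p\in T^*_{q_0}S^2:|p|=v\}.
\]
They are pairwise disjoint, and on their union $p\,\d q=v\,\d u$. For $u\in\pi\Z$ they fill out the punctured cotangent fibers at the two poles. A curve $(u,v,\theta)$ with $\d\theta=v\,\d u$ therefore sweeps out a Legendrian. In the coordinate $w$, where $\pi|w|^2=1/v$, this condition reads $\d u=\lambda_\C$, which also makes sense at the binding $w=0$.

Let $\mathcal D\subset\C$ be the union of the disk $\{\pi|w|^2<1/\delta\}$ and the sector $\{1/8<\theta<7/8\}$. Call a properly embedded curve $\gamma\subset\mathcal D$ \emph{admissible} if:
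\begin{itemize}
\item it arrives from infinity along a ray $\theta=\theta_-$ and leaves along a ray $\theta=\theta_+$, with $\theta_-<\theta_+$;
\item its \emph{area} $\int_\gamma\lambda_\C$ lies in $\pi\Z$.
\end{itemize}
Given $u_-\in\pi\Z$, integrate $\d u=\lambda_\C$ along $\gamma$, starting from $u_-$. The two ends sweep out punctured disks in cotangent fibers at the poles. Adding their centers gives an embedded Legendrian sphere $\Lambda(\gamma,u_-)\subset Y_\ot\setminus\Gamma^*$.

\begin{lemma}\label{lem:curves}
Up to Legendrian isotopy in $Y_\ot\setminus\Gamma^*$, the sphere $\Lambda(\gamma,u_-)$ depends only on $u_-$ and the area of $\gamma$.
\end{lemma}

\begin{proof}
Since $\mathcal D$ is a disk, any two admissible curves are isotopic through embedded curves with radial ends. It remains to keep the area constant. Far out along one end, replace the ray by a graph $\theta=\theta_-+b(y)$, where $y=\pi|w|^2$ and $b$ has compact support. This changes the area by $\pm\int b\,\d y$. Small functions $b$ with long support realize any prescribed value, smoothly in the isotopy parameter.
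\end{proof}

\subsubsection{Proof of Proposition \ref{prop:iso}}

\emph{Step 1: area $0$ gives the unknot.} Use normal coordinates $q$ at $q_0$. Let $T$ be a non-increasing function on $[0,v_0]$ which is positive and constant near $0$, and a positive multiple of $(v_0-v)^{3/2}$ near $v_0$. The front $\theta-p\cdot q=\frac12\pm T(|p|)$ over the $p$-plane is the flying saucer. It defines a standard unknot, which lies in a Darboux ball in the slab if $v_0,T,T'$ are small. Its profile is
\[
u=\mp T'(v),\qquad\theta=\tfrac12\pm(T(v)-vT'(v)).
\]
The two branches lie on opposite sides of $\theta=1/2$ and meet only at $v=v_0$. So this unknot is $\Lambda(\gamma,0)$ for an admissible curve of area $0$.

\emph{Step 2: crossing $\Gamma^*$ changes the area to $-\pi$.} For $t\in[3/4,5/4]$, choose a smooth family of embedded curves $\gamma_t$ of area $0$ which arrive along $\theta=1/2$, leave along $\theta=t$, and are radial where $\pi|w|^2\ge1/(2\delta)$. For example, join the two rays at the origin, round the corner, and correct the area nearby.

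Starting from $u=0$, the part of $\gamma_t$ in $\{\pi|w|^2\le1/(2\delta)\}$ sweeps out a Legendrian annulus. Close it up with the images in $Y_\ot$ of the two disks
\[
D\times\{1/2\}\quad\text{and}\quad D\times\{t\},\qquad\text{where }D=\{p\in T^*_{q_0}S^2:|p|\le2\delta\}.
\]
Since $|a|<1/30$, these images are disjoint, and we get embedded spheres $\Lambda_t$. The family meets $\Gamma^*$ only at the center of $D\times\{1\}$. The crossing is transverse, because $TD$, $\bd_\theta$ and $T\Gamma^*$ span the tangent space.

We have $\Lambda_{3/4}=\Lambda(\gamma_{3/4},0)$. To recognize $\Lambda_{5/4}$, apply $\tilde\varphi^{-1}$ to $D\times\{5/4\}$. Its profile becomes $u=f(v)$, $\theta=1/4-a(v)$, which lies in the slab. Orient the resulting plane curve from this end towards the ray $\theta=1/2$. It is admissible, and $u$ runs from $\pi$ to $0$ along it. So $\Lambda_{5/4}=\Lambda(\gamma,\pi)$ for a curve of area $-\pi$.

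\emph{Step 3: area $-\pi$ gives a loose sphere.} Put $c=4\pi+2$. In the coordinates $(\theta,1/v)$, take the polygonal path through
\[
(\tfrac38,\infty),\ (\tfrac38,c),\ (\tfrac14,c),\ (\tfrac14,1),\ (\tfrac34,1),\ (\tfrac34,c),\ (\tfrac58,c),\ (\tfrac58,\infty).
\]
It is embedded and has area $\frac12-\frac c4=-\pi$. Along it, $u$ decreases from $\pi$ to $\frac\pi2-\frac14$, increases to $\frac\pi2+\frac14$, and decreases to $0$. Smooth the path slightly, keeping the area, so that $\theta$ has exactly two critical points between the radial ends. We take these to be non-degenerate and located at $v=1/2$, with $v>1/2$ exactly between them. Let $K$ be the corresponding sphere, with $u_-=\pi$.

The front of its profile in the $(u,\theta)$-plane has three branches and two cusps. The first branch lies in $\theta\le3/8$ and the last in $\theta\ge5/8$. The middle branch has slope $v>1/2$, while the other two have slope less than $1/2$. So the front has no crossings and is a zig-zag.

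Away from the poles, $J^1S^2=J^1(0,\pi)\times T^*S^1$, and $K$ is the product of this stabilized arc with the zero section. Recall that a loose chart is the product of a stabilized arc with the zero section in a cotangent polydisk which is large compared with the zig-zag \cite{Mur12}. The slab contains the whole $T^*S^1$ factor, so $K$ has a loose chart in the slab.

Lemma \ref{lem:curves} joins the unknot of Step 1 to $\Lambda_{3/4}$, and $\Lambda_{5/4}$ to $K$, without meeting $\Gamma^*$. \qed

\subsection{The exact Lagrangians in dimension five}\label{sec:five}

\subsubsection{Filling a loose Legendrian}

\begin{prop}\label{prop:fill}
There is a loose Legendrian sphere $K'\subset Z$ with an exact Lagrangian filling in $SZ$ diffeomorphic to $S^2\times S^1$ minus a point.
\end{prop}

\begin{proof}
Reparametrize the isotopy of Proposition \ref{prop:iso} by $t\in\R$, constant for large $|t|$. Let $h_t$ be its contact Hamiltonian, and consider
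\[
(x,t)\mapsto\big(\rho_{h_t(x)/k}(i_t(x)),\,e^{kt}\big)\in SY_\ot .
\]
This map pulls $\lambda$ back to $\d(e^{kt}h_t/k)$. For large $k$ it is an embedding, and its projection to $Y_\ot$ is $C^1$-close to $i$. It therefore meets the cylinder $S\Gamma^*$ exactly once, transversally. Close its negative end with the standard Lagrangian disk bounded by the unknot, over the Darboux ball. We obtain a Lagrangian plane $F_0$, cylindrical over $K$ at infinity.

Legendrian surgery along a Lagrangian sphere in a page composes the monodromy with the right-handed twist along that sphere \cite{vK}. So there is a completed Weinstein cobordism $X$ from $Z$ to $Y_\ot$ with a single critical point $x_0$, an attaching sphere $\Gamma\subset Z$, and belt sphere $\Gamma^*$. Let $C^-$ and $C^+$ be the stable and unstable manifolds of $x_0$. The Liouville flow gives identifications
\[
X\setminus C^-=SY_\ot,\qquad X\setminus C^+=SZ,\qquad Y_\ot\setminus\Gamma^*=Z\setminus\Gamma,
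\]
under which $C^+\setminus\{x_0\}=S\Gamma^*$ and $C^-\setminus\{x_0\}=S\Gamma$. In particular $K$ is loose in $Z\setminus\Gamma$, and $F_0\subset X$ meets $C^+$ in one transverse point.

A compactly supported isotopy of $C^+$ moves this point to $x_0$. It extends to a compactly supported Hamiltonian isotopy of $X$ preserving $C^+$, so we may assume that $F_0\cap C^+=\{x_0\}$. Choose Darboux coordinates $(x,y)$ at $x_0$ with $C^+=\{x=0\}$ and $C^-=\{y=0\}$. Locally $F_0$ is a graph $y=\d G(x)$, where $G$ vanishes to second order at $0$. A cut-off of the Hamiltonian $\pm G(x)$ vanishes on $C^+$. Its flow thus preserves $C^+$, and it makes $F_0$ coincide with $C^-$ near $x_0$.

Now $F=F_0\setminus\{x_0\}\cong S^2\times\R$ lies in $X\setminus C^+=SZ$. The punctured neighborhood of $x_0$ in $F_0$ is a positive half-cylinder over $\Gamma$. Hence $F$ is an exact filling of the link $K\sqcup\Gamma$.

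A primitive of $\lambda|_F$ is constant on each of the two ends, and we can make the constants equal. Replace the end over $\Gamma$ by $\{(\rho_{b(r)}(x),r):x\in\Gamma\}$, where $b$ is compactly supported and small enough to avoid the other end. This changes the constant by $-\int b\,\d r$, which can be any number.

Finally, join $K$ to $\Gamma$ by an isotropic arc missing a loose chart of $K$, and perform ambient $0$-surgery along it \cite{DR16}. This gives an exact cobordism from $K\sqcup\Gamma$ to a connected sum $K'$. The cobordism consists of one $1$-handle, and its primitive vanishes on the negative end. A half-turn of the framing of the arc reverses the orientation of the handle, so we may take its union with $F$ to be orientable. This union is the required filling. The loose chart of $K$ is a loose chart of $K'$.
\end{proof}

\subsubsection{Capping}

We use the following case of \cite[Theorem 2.2]{EM}.

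\begin{quote}
\emph{Let $V$ be a connected three-manifold, $Y$ a contact five-manifold, and $j:V\to SY$ a proper embedding, cylindrical at $-\infty$ over a connected loose Legendrian. Suppose that $SY\setminus j(V)$ has infinite Gromov width, and that $\d j$ is homotopic to a Lagrangian monomorphism by a compactly supported homotopy of monomorphisms. Then a compactly supported isotopy takes $j$ to an exact Lagrangian embedding.}
\end{quote}

The manifold $Z$ is simply connected, since its page is. The sphere $K'$ is null-homologous by Proposition \ref{prop:fill}, and hence null-homotopic. By the Whitney trick it bounds an embedded three-disk in $Z\times[1,2]$. Take the connected sum of this disk with a copy of $N$ in a small six-ball, and attach a negative cylinder. We get a null-homotopic proper embedding $j$ of $V=N\setminus\{\mathrm{pt}\}$, cylindrical over $K'$. Its complement contains a positive half-symplectization, and so has infinite Gromov width.

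Trivialize $TV$ and the complex bundle $j^*TSZ$. Up to homotopy, $\d j$ is then a map to the Stiefel manifold $V_{6,3}=SO(6)/SO(3)$ which sends the end of $V$ into the space $U(3)$ of Lagrangian frames. Since $\pi_2U(3)=0$, the map on the end extends to a map $V\to U(3)$.

As $V_{6,3}$ is $2$-connected, there is a single obstruction to a compactly supported homotopy between this extension and $\d j$. It lies in $H^3_c(V;\pi_3V_{6,3})=\pi_3V_{6,3}$. Both maps in
\[
\pi_3U(3)\to\pi_3SO(6)\to\pi_3V_{6,3}
\]
are onto, because $\pi_3(SO(6)/U(3))=\pi_3(\C P^3)=0$ and $\pi_2SO(3)=0$. Changing the extension on a ball therefore removes the obstruction.

So $K'$ has an exact Lagrangian cap diffeomorphic to $V$. Push the cap up by the Liouville flow and glue it to the filling of Proposition \ref{prop:fill}. The result is an embedded Lagrangian $(S^2\times S^1)\#N$. It is exact, since both pieces are exact and their overlap is connected. With Proposition \ref{prop:weak}, this proves the first part of Theorem \ref{thm:lag}.

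\subsection{Higher dimensions}\label{sec:higher}

The next lemma combines the fiber sums of \cite{Pre} with the weak fillings of \cite{MNW}; see also \cite{Gir}.

\begin{lemma}\label{lem:product}
Let $(W,\omega)$ be a weak filling of a closed connected contact manifold $Y^{2m+1}$, and let $\Sigma$ be the closed surface of genus two. There is a contact form on $Y\times\Sigma$ which is weakly filled by $W\times\Sigma$ and equals $\alpha+y\,\d x$ on $Y\times\mathcal A$. Here $\alpha$ is a contact form for $Y$, and $\mathcal A=\R/\Z\times(-c,c)$ is a non-separating annulus in $\Sigma$.
\end{lemma}

\begin{proof}
By \cite{Bou}, there are a contact form $\alpha$ for $Y$ and functions $\phi_1,\phi_2$ on $Y$ such that $\alpha+\kappa$ is a contact form on $Y\times T^2$, where $\kappa=\phi_1\d x_1-\phi_2\d x_2$. Orient $T^2$ so that its volume form is $\Xi\wedge\mathrm{vol}_{T^2}$, with $\Xi$ a positive volume form on $Y$.

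Take a connected double cover of $T^2$, and join the two preimages of a point by a tube. This gives $\Sigma$ and a smooth map $e:\Sigma\to T^2$. We take $e$ to be constant on the closed tube and an orientation-preserving local diffeomorphism elsewhere. Choose a one-form $\nu$ on $\Sigma$ which equals $y\,\d x$ near the tube, with $\d\nu>0$ there. For $\beta=\alpha+\epsilon e^*\kappa+\epsilon^2b\,\nu$ we have
\[
\beta\wedge\d\beta^{m+1}=\epsilon^2\big(\Xi\wedge e^*\mathrm{vol}_{T^2}+b(m+1)\,\alpha\wedge\d\alpha^m\wedge\d\nu\big)+O(\epsilon^3).
\]
The bracket is positive for small $b>0$. So $\beta$ is contact for small $\epsilon$, and it has the required form over the tube after rescaling $y$.

Consider $\beta\wedge(\omega+\mathrm{vol}_\Sigma+t\,\d\beta)^{m+1}$ as a polynomial in $t$. The coefficient of $t^{m+1}$ is positive. As $\epsilon\to0$, the other coefficients converge to those of
\[
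(m+1)\,\alpha\wedge(\omega+t\,\d\alpha)^m\wedge\mathrm{vol}_\Sigma .
\]
This polynomial is positive for $t\ge0$ and has positive leading coefficient. Hence the weak filling inequality holds for small $\epsilon$.
\end{proof}

If $L\subset SY$ is an exact Lagrangian, then so is $L\times\{y=0\}\subset S(Y\times\mathcal A)$. Apply the lemma repeatedly, starting from $S^2\times S^1\subset SZ$, to obtain $Y_m=Z\times\Sigma^{m-2}$. The first Chern class of its filling $W\times\Sigma^{m-2}$ vanishes on spheres, so $Y_m$ is tight. This completes the proof of Theorem \ref{thm:lag}. \qed

\subsection{Proof of Theorem \ref{thm:obs}}\label{sec:obs}

We adapt Gromov's argument \cite{Gro}. The difficulty is that $L$ need not be Lagrangian for the symplectic form of the filling. We set things up so that they also apply in \S\ref{sec:main}.

\subsubsection{A moduli space in the completed filling}

Let $\sigma$ be any closed two-form on $Y$ cohomologous to $\omega|_Y$. By \cite[\S2]{MNW}, $W$ has a completion $\hat W$ with an end $\{r\ge r_0\}\subset SY$ on which $\omega=\sigma+\d\lambda$. Fix a cylindrical $\d\lambda$-compatible almost complex structure on $SY$ with $\lambda\circ J=\d r$. After increasing $r_0$, it is tamed by $\omega$ on the end. Extend it to an $\omega$-tame structure $J$ on $\hat W$, generic away from the end. By the maximum principle, non-constant holomorphic spheres avoid $\{r>r_0\}$.

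Let $L_0,L_1\subset\{r>2r_0\}$ be Lagrangians for $\d\lambda$, and let $x\in L_0\cap L_1$. We assume that $L_0$ is closed, and that either $L_1=L_0$, or $L_1$ is transverse to $L_0$ and cylindrical outside a compact set. Let $H_t$ be compactly supported in $\{r>2r_0\}$, with $\d\lambda$-Hamiltonian vector field $X_H$, time-one map $\phi_H$, and oscillation energy $\|H\|$.

Choose cut-off functions $\beta_R:\R\to[0,1]$, $R\ge0$, supported in $[-R-1,R+1]$ and monotone on each half-line. We require $\beta_0=0$, and $\beta_R=1$ on $[-R,R]$ for $R\ge1$. Let $\mathcal M$ be the space of pairs $(R,u)$, where $u:\R\times[0,1]\to\hat W$ has finite area and satisfies
\[
\bd_su+J(\bd_tu-\beta_R(s)X_H)=0,\qquad u(\R\times\{i\})\subset L_i,\qquad u(-\infty)=x .
\]
In the transverse case we also require $u(+\infty)=x$. If $L_0=L_1$, we regard $u$ as a map of the closed disk. In both cases $u$ must be homotopic to the constant map, subject to these boundary conditions. The expected dimension of $\mathcal M$ is one.

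Define the \emph{collar energy}
\[
E_+(u)=\int_{u^{-1}\{r>r_0\}}\d\lambda(\bd_su,J\bd_su)\,\d s\,\d t .
\]
Apply Stokes' theorem on $u^{-1}\{r\ge r_1\}$, for regular values $r_1\downarrow r_0$. The boundary term along $u^{-1}\{r=r_1\}$ is non-positive, since $\lambda\circ J=\d r$. Therefore
\begin{equation}\label{eq:collar}
E_+(u)\le\int_{\bd(\R\times[0,1])}u^*\lambda+\|H\|.
\end{equation}
For $(R,u)\in\mathcal M$ the integral vanishes, by the homotopy condition.

\begin{lemma}\label{lem:moduli}
Suppose that:
\begin{enumerate}
\item $\int u^*\omega$ is bounded on the part of $\mathcal M$ where $R$ is bounded;
\item there is $\hbar>\|H\|$ such that $E_+\ge\hbar$ for every non-constant holomorphic disk on $L_0$ or $L_1$ and, in the transverse case, for every non-constant holomorphic strip between them.
\end{enumerate}
Assume that (i) also holds after small perturbations of the Hamiltonian term in $\{r>2r_0\}$. Then $\phi_H(L_0)\cap L_1\ne\emptyset$.
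\end{lemma}

\begin{proof}
Suppose that the intersection is empty. At $R=0$, \eqref{eq:collar} shows that the only solution is the constant one, which is regular.

There are no solutions for large $R$. Indeed, for some $s\in[-R,R]$, the integral of $|\bd_su|^2$ over the part of $\{s\}\times[0,1]$ mapped into the end is at most $\|H\|/2R$. By Gronwall's inequality, the path $u(s,\cdot)$ then stays close to the trajectory of $X_H$ through $u(s,0)$. So it ends close to $\phi_H(L_0)$, and cannot end on $L_1$.

For bounded $R$, the maximum principle confines $u$ to a compact set. Since $X_H$ is supported in the end, the Cauchy-Schwarz inequality gives
\[
\int\omega(\bd_su,J\bd_su)\,\d s\,\d t\le\int u^*\omega+C\sqrt{(R+1)E_+(u)} .
\]
So (i) bounds the total area, and Gromov compactness applies; see \cite{FZ} for totally real boundary conditions. By (ii) and \eqref{eq:collar}, no disk or strip splits off.

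Make a small generic $(R,s,t)$-dependent perturbation of the Hamiltonian term in $\{r>2r_0\}$, for $R>0$. Every solution visits this region, so $\mathcal M$ becomes regular. The estimates above persist, up to an arbitrarily small error in \eqref{eq:collar}. By semipositivity, sphere bubbling has codimension at least two \cite[Chapter 6]{MS}. Thus $\mathcal M$ is a compact one-manifold with exactly one boundary point, which is impossible.
\end{proof}

\subsubsection{Conclusion of the proof}

Suppose that $\sigma$ vanishes on $\pi_2(L)$. The Liouville flow moves $L$ through exact Lagrangians and eventually displaces it. So some compactly supported $H$ has $\phi_H(L)\cap L=\emptyset$. Translate $L$ and $H$ into $\{r>2r_0\}$, and take $L_0=L_1=L$. We check the hypotheses of Lemma \ref{lem:moduli}, which then gives a contradiction.

Since $L$ is exact, \eqref{eq:collar} with $H=0$ shows that holomorphic disks on $L$ are constant. This gives (ii).

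For (i) we use the reverse isoperimetric inequality in Duval's form \cite{Duv}. For a pseudoholomorphic curve with boundary on a compact totally real submanifold, it bounds the length of the boundary by a constant times the area of the curve in a fixed neighborhood of that submanifold. Apply it to the graph of $u$ in $D^2\times\hat W$. The graph has boundary on $\bd D^2\times L$, and for bounded $R$ it is holomorphic for a compact family of almost complex structures. Its area near $\bd D^2\times L$ is at most $C(1+E_+(u))$. Hence the loop $u|_{\bd D^2}$ has bounded length.

Now $u$ is homotopic, relative to its boundary, to a disk $\Delta$ in $L$, and $\int u^*\omega=\int_\Delta\sigma$. As $\sigma$ vanishes on $\pi_2(L)$, this number depends only on the boundary loop. It is bounded on contractible loops of bounded length, because each such loop is joined to one of finitely many model loops by an annulus of bounded area. This gives (i), for the perturbed equation as well. \qed

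\subsection{Proof of Theorem \ref{thm:main}}\label{sec:main}

Let $Y=Y_{n-1}$, let $Q=\R\times SY$, and let $A=\d z+\lambda$. Part (i) follows from Theorem \ref{thm:lag} and $(\ast)$.

\subsubsection{Tightness}

Take $\alpha$ as in Lemma \ref{lem:product} and put $y=1/r$. Then $A/r=\alpha+y\,\d z$. The map $(z,y)\mapsto(kz,y/k)$ preserves $y\,\d z$. For large $k$, it embeds a neighborhood of any given compact subset of $Q$ into $Y\times\R\times(-c,c)$, and hence into $Y\times\tilde{\mathcal A}$ for a finite cyclic cover $\tilde{\mathcal A}$ of $\mathcal A$.

Since $\mathcal A$ is non-separating, this cover extends to a finite cover $\tilde\Sigma\to\Sigma$. Pulling back the filling of Lemma \ref{lem:product} gives a weak filling of $Y\times\tilde\Sigma$ whose first Chern class vanishes on spheres. This proves (iii). It also proves that $Q$ is tight, since overtwisted disks are compact.

\subsubsection{The unknot}

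Following Usher \cite{Ush}, we test the Legendrian against a small closed Lagrangian. Fix any contact form on $Q$, and a standard unknot $U$ in a Darboux ball $\mathcal B$. Let $O\subset\mathcal B$ be a small ball meeting $U$ and missing some Legendrian isotopic to $U$. Fix a Lagrangian torus $L_0\subset SO\cap\{r<1\}$ whose intersection with the cylinder $SU$ is transverse and non-empty. Also fix the cylindrical structure $J$ over $\mathcal B$.

By the monotonicity lemma, there is $\hbar>0$ such that every non-constant holomorphic disk on $L_0$, and every non-constant holomorphic strip between $L_0$ and $SU$, has $\d\lambda$-area at least $\hbar$ in a fixed small neighborhood of $L_0$. The constant depends only on the data in that neighborhood.

Suppose that the pseudo-metric is degenerate on the class of $U$. By \cite{RZ} it vanishes. So there is a compactly supported contact isotopy $\phi_t$ with $\phi_1(U)\cap O=\emptyset$, whose Hamiltonian satisfies $\int_0^1\max|h_t|\,\d t<\hbar/3$. Let $\Phi_t$ be its lift to $SQ$. The Hamiltonian of $\Phi_t^{-1}$ takes the value $-(rh_t)(y)$ at the point $\Phi_t^{-1}(y)$. Cutting it off near $\Phi_t^{-1}(L_0)$ gives a compactly supported $H$ with
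\[
\|H\|<\hbar\qquad\text{and}\qquad\phi_H(L_0)\cap SU=\emptyset .
\]

Let $L_1\subset S\mathcal B$ be the standard Lagrangian disk filling of $U$. Push it down by the Liouville flow until it agrees with $SU$ near $L_0$ and on the support of $H$. All of these objects lie over a compact subset of $Q$. Embed a neighborhood of that subset into a closed manifold with a semipositive weak filling, as above, and extend the contact form.

Choose $\sigma$ to vanish over $\mathcal B$. After multiplying $\omega$ by a small constant and rescaling $r$, we may assume that everything lies in $\{r>2r_0\}$. Now $L_0$ and $L_1$ are Lagrangian for $\omega$, so $\int u^*\omega=0$ on $\mathcal M$. Holomorphic disks on the exact Lagrangian $L_1$ are constant by \eqref{eq:collar}. The other disks and strips have collar energy at least $\hbar$. Lemma \ref{lem:moduli} gives $\phi_H(L_0)\cap L_1\ne\emptyset$, a contradiction. This proves (ii). \qed

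\begin{thebibliography}{MNW13}
\bibitem[BEM15]{BEM} M. S. Borman, Y. Eliashberg, and E. Murphy. Existence and classification of overtwisted contact structures in all dimensions. \emph{Acta Math.} 215 (2015).
\bibitem[Bou02]{Bou} F. Bourgeois. Odd dimensional tori are contact manifolds. \emph{Int. Math. Res. Not.} (2002).
\bibitem[Can23]{Can} D. Cant. Remarks on the oscillation energy of Legendrian isotopies. arXiv:2301.06205.
\bibitem[CDK13]{CDK} R. Chiang, F. Ding, and O. van Koert. Non-fillable invariant contact structures on principal circle bundles and left-handed twists. arXiv:1312.3526.
\bibitem[Che00]{Che} Yu. Chekanov. Invariant Finsler metrics on the space of Lagrangian embeddings. \emph{Math. Z.} 234 (2000).
\bibitem[CMP19]{CMP} R. Casals, E. Murphy, and F. Presas. Geometric criteria for overtwistedness. \emph{J. Amer. Math. Soc.} 32 (2019).
\bibitem[dPN26]{dPN} \'A. del Pino and L. Nakamura. The size of an overtwisted disk. arXiv:2610.35755.
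\bibitem[DR16]{DR16} G. Dimitroglou Rizell. Legendrian ambient surgery and Legendrian contact homology. \emph{J. Symplectic Geom.} 14 (2016).
\bibitem[DR23]{DR23} G. Dimitroglou Rizell. Exact Lagrangians in four-dimensional symplectisations. arXiv:2302.02749.
\bibitem[DRS24]{DRS} G. Dimitroglou Rizell and M. Sullivan. The persistence of a relative Rabinowitz-Floer complex. \emph{Geom. Topol.} 28 (2024).
\bibitem[Duv16]{Duv} J. Duval. On a result by Y. Groman and J. P. Solomon. \emph{Math. Ann.} 364 (2016).
\bibitem[EM13]{EM} Y. Eliashberg and E. Murphy. Lagrangian caps. \emph{Geom. Funct. Anal.} 23 (2013).
\bibitem[FZ15]{FZ} U. Frauenfelder and K. Zehmisch. Gromov compactness for holomorphic discs with totally real boundary conditions. \emph{J. Fixed Point Theory Appl.} 17 (2015).
\bibitem[Gir20]{Gir} F. Gironella. On some examples and constructions of contact manifolds. \emph{Math. Ann.} 376 (2020).
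\bibitem[Gro85]{Gro} M. Gromov. Pseudo holomorphic curves in symplectic manifolds. \emph{Invent. Math.} 82 (1985).
\bibitem[Hed24]{Hed} J. Hedicke. Lorentzian distance functions in contact geometry. \emph{J. Topol. Anal.} 16 (2024).
\bibitem[MNW13]{MNW} P. Massot, K. Niederkr\"uger, and C. Wendl. Weak and strong fillability of higher dimensional contact manifolds. \emph{Invent. Math.} 192 (2013).
\bibitem[MS12]{MS} D. McDuff and D. Salamon. \emph{$J$-holomorphic curves and symplectic topology}. Second edition, Amer. Math. Soc., 2012.
\bibitem[MS18]{MuS} E. Murphy and K. Siegel. Subflexible symplectic manifolds. \emph{Geom. Topol.} 22 (2018).
\bibitem[Mur12]{Mur12} E. Murphy. Loose Legendrian embeddings in high dimensional contact manifolds. arXiv:1201.2245.
\bibitem[Mur13]{Mur13} E. Murphy. Closed exact Lagrangians in the symplectization of contact overtwisted disks. arXiv:1304.6620.
\bibitem[Nak23]{Nak} L. Nakamura. Legendrians with vanishing Shelukhin-Chekanov-Hofer metric. arXiv:2301.07575.
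\bibitem[Nie06]{Nie} K. Niederkr\"uger. The plastikstufe -- a generalization of the overtwisted disk to higher dimensions. \emph{Algebr. Geom. Topol.} 6 (2006).
\bibitem[Pre07]{Pre} F. Presas. A class of non-fillable contact structures. \emph{Geom. Topol.} 11 (2007).
\bibitem[RZ18]{RZ} D. Rosen and J. Zhang. Chekanov's dichotomy in contact topology. arXiv:1808.08459.
\bibitem[Sei08]{Sei} P. Seidel. Lectures on four-dimensional Dehn twists. In \emph{Symplectic 4-manifolds and algebraic surfaces}, Lecture Notes in Math. 1938, Springer, 2008.
\bibitem[Ush21]{Ush} M. Usher. Local rigidity, contact homeomorphisms, and conformal factors. \emph{Math. Res. Lett.} 28 (2021).
\bibitem[vK17]{vK} O. van Koert. Lecture notes on stabilization of contact open books. \emph{M\"unster J. Math.} 10 (2017).
\bibitem[Wan15]{Wan} A. Wand. Tightness is preserved by Legendrian surgery. \emph{Ann. of Math.} 182 (2015).
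\end{thebibliography}

\end{document}
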